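\documentclass{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lem]{Remark}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathcal T}}
\def\B{{\mathcal B}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Intersection points and the length spectrum]{Intersection points of loops and the length spectrum of a generic hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed hyperbolic surface has about $e^L/L$ closed geodesics of length at most $L$. Since different geodesics can have equal lengths in every hyperbolic metric, one may ask how many different lengths there are when the metric is generic.

We show that in every genus there are at least a constant times $e^L/L^2$ of them. Thus the generic length spectrum, counted without multiplicities, has full exponential growth, and its mean multiplicity is $O(L)$.

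One step of the proof resembles the idea, used by Cahn and Chernov for the Andersen-Mattes-Reshetikhin bracket, that intersection points of geodesics do not cancel once each of them is recorded as a chord diagram. We recover the contribution of a single intersection point from a zero of the trace function.
\end{abstract}

\maketitle

\section{Basic definitions and main results}

In this paper $F$ is a closed connected oriented surface of genus at least two, and $\T$ is its Teichm\"uller space. For a nontrivial free homotopy class $\alpha$ of loops and $X\in\T$, we write $\ell_\alpha(X)$ for the length of the geodesic in $\alpha$. The function $\ell_\alpha$ is real analytic on $\T$. Two classes $\alpha,\beta$ are {\it length equivalent\/} if $\ell_\alpha=\ell_\beta$ on all of $\T$.

Let $P_X(L)$ be the number of oriented closed geodesics on $X$ of length at most $L$, and let $N_X(L)$ be the number of {\it different\/} lengths that they have. The quotient $P_X(L)/N_X(L)$ is the {\it mean multiplicity\/} of the length spectrum. Huber~\cite{Huber} proved that $P_X(L)\sim e^L/L$ for every $X$.

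The function $N_X$ is much less understood. Horowitz~\cite{Horowitz} found arbitrarily large sets of nonconjugate words with the same $SL_2$ trace, and Randol~\cite{Randol} deduced that multiplicities are unbounded on every $X$. The resulting equivalence relation was studied by Ginzburg and Rudnick~\cite{GR} and by Leininger~\cite{Leininger}. For arithmetic $X$ one has $N_X(L)=O(e^{L/2})$, see Luo and Sarnak~\cite{LS}, so the mean multiplicity is exponentially large. The conjectures of Sarnak~\cite{Sarnak} and Schmutz~\cite{Schmutz} say that such slow growth characterizes arithmetic surfaces.

A generic surface is expected to lie at the other extreme and to have small multiplicities, see~\cite{BGGS}. This raises the problem of whether $N_X(L)=e^{(1-o(1))L}$ for generic $X$. The strongest earlier result that we know is due to Hao~\cite{Hao}. It says that for each $\epsilon>0$ and each genus at least three, the surfaces for which $N_X(L)$ grows faster than $e^{(1-\epsilon)L}$ form a set of positive Weil-Petersson volume. To our knowledge, no closed hyperbolic surface was known to have subexponential mean multiplicity.

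We prove the following theorem.

\begin{mainthm}\label{main}
For every $X\in\T$ there is $\kappa>0$ such that, for all sufficiently large $L$, there are at least $\kappa e^L/L^2$ free homotopy classes $\alpha$ with $\ell_\alpha(X)\le L$, no two of which are length equivalent.
\end{mainthm}

Section~\ref{proofmain} is devoted to its proof. The theorem solves the problem above in every genus.

\begin{mainthm}\label{generic}
Let $X\in\T$ lie outside a certain countable union of proper real analytic subsets. Then there are $\kappa,C>0$ such that
$$\kappa\,\frac{e^L}{L^2}\le N_X(L)\le C\,\frac{e^L}{L}$$
for all large $L$. In particular, the mean multiplicity is $O(L)$, and the Fuchsian group of $X$ has $x^{2-o(1)}$ different traces in $[0,x]$.
\end{mainthm}

The exceptional set has measure zero and is meager. It cannot be omitted, because of the arithmetic surfaces. Note that the two bounds differ by a factor of $L$. We do {\bf not} prove that the mean multiplicity is bounded.

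\begin{remark}
{\it The origin of the techniques.\/} The theme of keeping intersection points separate is shared with Cahn and Chernov~\cite{CC}, and the analogy is explained in Section~\ref{chords}. Normal forms in amalgamated products were used by Chas~\cite{Chas} to rule out cancellation in the Goldman bracket with a simple loop. The polynomial~\eqref{poly} below is the partition function of a one-dimensional Ising chain, and the use of its zeros is in the spirit of Lee and Yang~\cite{LY}. Lemma~\ref{spread} combines Birkhoff's contraction principle for positive matrices~\cite{Birkhoff} with Esseen's Fourier method~\cite{Esseen}. We prove the forms of these two tools that we need.
\end{remark}

\section{Chord Diagrams and the Twist Flow}\label{chords}

This section is motivational. Let $d$ be a simple closed geodesic and let $\gamma$ be another closed geodesic. An intersection point $p$ gives two elements $d_p,\gamma_p\in\pi_1(F,p)$. Goldman's bracket~\cite{Goldman} keeps only the conjugacy class of their product. The Andersen-Mattes-Reshetikhin bracket~\cite{AMR} keeps the {\it chord diagram\/} $d\bullet_p\gamma$, that is, the pair $(d_p,\gamma_p)$ up to simultaneous conjugation.

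Cahn and Chernov~\cite{CC} showed that these diagrams never cancel. Centralizers in $\pi_1(F)$ are cyclic, so an equality of two diagrams is an equality of double cosets of cyclic groups. It would produce two different homotopic geodesic arcs with the same ends, which is impossible.

The length function mixes the intersection points together. For example, its derivative under twisting along $d$ is the sum of the cosines of all the intersection angles~\cite{Wolpert}. Our plan is to undo this mixing for one point.

If the holonomy of $d_p$ is diagonal, then the ratio of the diagonal entries of the holonomy of $\gamma_p$ depends only on $d\bullet_p\gamma$. The trace of $\gamma$ vanishes when this ratio is $-1$. Suppose that $\gamma$ winds along $d$ much longer at $p$ than anywhere else. Then there is such a zero, at a nonreal value of the twist, at which the rest of $\gamma$ stays under control. A length equivalent loop has the same zero, and so we can compare two individual chord diagrams. The comparison rests on Lemma~\ref{nocancel}, a quantitative form of the fact that different double cosets give different geodesic arcs.

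\section{Arcs, Words and Positive Matrices}

Fix a simple closed curve $d$ that cuts $F$ into a one-holed torus $F_1$ and a surface $F_2$. Take the base point on $d$ and put $G_i=\pi_1(F_i)$, so that $\pi_1(F)=G_1*_{\langle d\rangle}G_2$. Put $d_1=d$ and $d_2=d^{-1}$, with $d$ oriented so that $F_i$ lies to the right of $d_i$. We use the matrices
$$E(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
H(t)=\begin{pmatrix}\cosh\frac t2&\sinh\frac t2\\ \sinh\frac t2&\cosh\frac t2\end{pmatrix},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Note that $E(t)J=JE(-t)$, and that $M^\top=JM^{-1}J^{-1}$ for $M\in SL_2(\R)$.

{\bf Arcs.} Give $F_i$ a hyperbolic structure with geodesic boundary of length $\ell$. Choose its holonomy $\rho_i:G_i\to PSL_2(\R)$ so that $\rho_i(d_i)=E(\ell)$. The universal cover of $F_i$ then lies to the right of the imaginary axis $D$. Its other boundary lines are the half circles $aD$, $a\in G_i\setminus\langle d\rangle$. Different cosets $a\langle d\rangle$ give half circles over disjoint closed intervals of $(0,\infty)$. The order of these intervals does not depend on the hyperbolic structure.

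Let $h(a)$ be the logarithm of the geometric mean of the ends of $aD$, and let $\delta(a)$ be the distance from $D$ to $aD$. Fix once and for all an element $a_i^*\in G_i\setminus\langle d\rangle$. We always normalize $\rho_i$, by conjugating it with a diagonal matrix, so that $h(a_i^*)=0$. Put
$$U_i=\{u\in G_i\setminus\langle d\rangle:\ 0\le h(u)<\ell,\ 0\le h(u^{-1})<\ell\}.$$
These conditions only involve the order of the intervals, so $U_i$ does not depend on the structure. Also $U_i^{-1}=U_i$. We call the elements of $U_1$ and $U_2$ {\it arcs}. Since $h(d_i^kad_i^{k'})=h(a)+k\ell$, every element of $G_i\setminus\langle d\rangle$ has a unique expression
\begin{equation}\label{double}
d_i^k\,u\,d_i^{k'},\qquad u\in U_i,\quad k,k'\in\Z.
\end{equation}

For $u\in U_i$ the transformation $\rho_i(u)J$ maps $(0,\infty)$ onto the interval under $uD$. Hence it is represented by a matrix $A(u)\in SL_2(\R)$ with positive entries.

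\begin{lem}\label{entries}
We have $A(u^{-1})=A(u)^\top$ and $A(u)=E(h(u))H(\delta(u))E(h(u^{-1}))$. The ratio of any two entries of $A(u)$ is at most $e^{2\ell}\cosh(\ell/2)$, and
$$A(u)_{11}A(u)_{22}=\cosh^2(\delta(u)/2)\ge\coth^2(\ell/2).$$
\end{lem}

\begin{proof}
The first identity follows from the formula for $M^\top$. Every positive matrix in $SL_2(\R)$ has the form $E(h)H(\delta)E(h')$. It maps $D$ to the half circle with ends $e^h\tanh(\delta/2)$ and $e^h\coth(\delta/2)$, which is at distance $\delta$ from $D$. This identifies $h$ and $\delta$, and transposing identifies $h'$. The Collar Theorem~\cite[Theorem 4.1.1]{Buser} gives $\sinh(\delta(u)/2)\ge1/\sinh(\ell/2)$, and both estimates follow.
\end{proof}

{\bf Words.} A {\it letter\/} of $G_i$ is an element $d_i^ku$ with $u\in U_i$. We call $k$ its {\it exponent}. A {\it block\/} is a letter of $G_1$ followed by a letter of $G_2$, and a {\it word\/} is a finite, possibly empty, sequence of blocks. We write $\B$ for the set of blocks and $\B^j$ for the set of words with $j$ blocks.

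By the normal form theorem for amalgamated products, different words represent different cosets of $\langle d\rangle$ in $\pi_1(F)$. Moreover, every element whose reduced form starts in $G_1$ and ends in $G_2$ equals $Wd^k$ for some word $W$ and some $k\in\Z$.

The points of $\T$ correspond to the triples $(\rho_1,\rho_2,t)$, where $\rho_1,\rho_2$ are as above with a common $\ell$, and $t\in\R$ is the twist. The holonomy $\rho$ of such a point equals $\rho_1$ on $G_1$ and $E(-t)J\rho_2J^{-1}E(t)$ on $G_2$. So if the letters of a word $W$ have exponents $k_1,\dots,k_m$ and arcs $u_1,\dots,u_m$, then $\rho(W)$ is represented by
\begin{equation}\label{product}
M(W)=\prod_{i=1}^m E(k_i\ell)A(u_i)E(t).
\end{equation}

{\bf Six test curves.} Essential simple closed curves and essential simple arcs in $F_1$ are indexed by their slopes. Let $c_\nu$ be the closed curve of slope $\nu$, for $\nu=1,\dots,6$. For $u\in U_1$ let $I_\nu(u)$ be the number of lifts of $c_\nu$ that separate $D$ from $uD$, and put $I(u)=(I_1(u),\dots,I_6(u))$. Put $I(u)=0$ for $u\in U_2$, and extend $I$ to words by adding over their arcs. On $\Z^6$ we use the maximum norm.

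Let $\omega_b\in U_1$ be a simple arc of slope $b\in\Z$. Then $I_\nu(\omega_b)=|\nu-b|$. For $1\le b\le 6$ the vector $I(\omega_{b+1})-2I(\omega_b)+I(\omega_{b-1})$ is twice the $b$-th basis vector. Hence {\it the vectors $I(\omega_0),\dots,I(\omega_7)$ affinely span $\R^6$.}

\begin{lem}\label{twist}
Fix $u\in U_1$, and twist a hyperbolic structure on $F_1$ by the distance $\theta$ along $c_\nu$. Then $\delta(u)=\theta I_\nu(u)+O(1)$ as $\theta\to+\infty$.
\end{lem}

\begin{proof}
Put $n=I_\nu(u)$. Consider $D$, the $n$ separating lifts in their order, and $uD$. Orient each of these lines so that the next one is on its right, orient the last one so that the previous one is on its left, and mark a point on each. Consecutive lines have disjoint closures, so their frames are related by positive matrices $H_0,\dots,H_n$.

After the twist, the first frame is related to the last by $H_0E(\pm\theta)H_1\cdots E(\pm\theta)H_n$. Every entry of this matrix is comparable to $e^{n\theta/2}$, and the product of its diagonal entries is $\cosh^2(\delta(u)/2)$.
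\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

Let $s$ be a positive integer. An arc $u\in U_i$ is {\it $s$-tame\/} if
$$u\in\langle d\rangle\,u'\,d_i^{\,j}\,u''\,\langle d\rangle\ \text{ with }u',u''\in U_i\quad\text{implies}\quad|j|\le s.$$
Informally, $u$ does not wind more than $s$ times along the boundary of $F_i$. If $u$ is $s$-tame, then so is $u^{-1}$. A word is {\it $s$-tame\/} if all its arcs are $s$-tame and all its exponents have absolute value at most $s$.

Let $y\in\Z^6$. A word is {\it $y$-balanced\/} if it can be written as $PVQ$, with $V$ nonempty, so that
\begin{equation}\label{balanced}
\|y+I(P)-I(Q)\|\le\|I(B)\|,
\end{equation}
where $B$ is either the first or the last block of $V$. Neither definition involves a metric.

\begin{prop}\label{rigid}
Let $u_*\in U_1$, let $v_*\in U_2$ be $s$-tame, and put $B_0=d^{\,2s+25}u_*v_*$. Let $W\ne W'$ be nonempty $s$-tame words. If $B_0W$ and $B_0W'$ are length equivalent, then $W$ is $I(u_*)$-balanced.
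\end{prop}

We prove this in Subsections~\ref{subcancel} and~\ref{subzero}. In Subsections~\ref{subcount} and~\ref{subspread} we show that a positive proportion of all words are tame and not balanced.

\subsection{Different letters do not cancel}\label{subcancel}
In this subsection and the next one {\bf we only use structures with $\ell=1$.} By Lemma~\ref{entries}, the entries of $A=A(u)$ are then within a factor of $10$ of each other. Put $\tau(u)=A_{22}^{-2}$. Then $\tau(u)\le10$, and $\tau(u)$ is comparable to $e^{-\delta(u)}$ with absolute constants. Also $\tau(u^{-1})=\tau(u)$.

Let $\mu_u$ be the M\"obius transformation given by $A$. For $|x|,|x'|\le1/20$ we have
\begin{equation}\label{mobius}
\tfrac12A_{22}\le A_{21}x+A_{22}\le\tfrac32A_{22},\qquad \tfrac1{30}\le\mu_u(x)\le30,
\end{equation}
and therefore
\begin{equation}\label{contract}
\tfrac49\,\tau(u)|x-x'|\le|\mu_u(x)-\mu_u(x')|\le4\,\tau(u)|x-x'|.
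\end{equation}

\begin{lem}\label{nocancel}
Let $a=d_i^ku$ and $a'=d_i^{k'}u'$ be different letters of $G_i$ whose arcs are $s$-tame. If $|x|,|x'|\le e^{-s}/100$, then
$$|e^k\mu_u(x)-e^{k'}\mu_{u'}(x')|\ge\kappa\,\tau(u),$$
where $\kappa>0$ depends only on $s,k,k'$, and not on the hyperbolic structure.
\end{lem}

\begin{proof}
By the uniqueness in~\eqref{double} we have $a^{-1}a'\notin\langle d\rangle$. So $a^{-1}a'=d_i^{\,j}u''d_i^{\,j'}$ for some arc $u''$. Then
$$u'\in\langle d\rangle\, u\,d_i^{\,j}u''\langle d\rangle\qquad\text{and}\qquad u\in\langle d\rangle\, u'd_i^{-j'}(u'')^{-1}\langle d\rangle.$$
Tameness gives $|j|,|j'|\le s$.

Put $Y=E(k)A(u)$ and $Y'=E(k')A(u')$. These matrices represent $\rho_i(a)J$ and $\rho_i(a')J$, so
\begin{equation}\label{quotient}
Y^{-1}Y'=\pm J^{-1}E(j)A(u'')E(-j').
\end{equation}
Let $\mathbf x=(x,1)^\top$ and $\mathbf x'=(x',1)^\top$. Since $\det(\mathbf x,J^{-1}\mathbf y)=-\mathbf x^\top\mathbf y$ for every vector $\mathbf y$, we get
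$$|\det(Y\mathbf x,Y'\mathbf x')|=e^{(j'-j)/2}\,\bigl|(e^jx,1)\,A(u'')\,(e^{-j'}x',1)^\top\bigr|\ge\tfrac12e^{-s}A(u'')_{22}.$$
The last inequality holds because $|e^jx|$ and $|e^{-j'}x'|$ are at most $1/100$.

The difference in the statement is this determinant divided by the second coordinates of $Y\mathbf x$ and $Y'\mathbf x'$. By~\eqref{mobius}, its absolute value is at least a constant times $A(u'')_{22}/(A(u)_{22}A(u')_{22})$. Finally, \eqref{quotient} shows that $A(u')_{22}$ is at most a constant times $A(u)_{22}A(u'')_{22}$.
\end{proof}

\subsection{The proof of Proposition~\ref{rigid}}\label{subzero}
Let the letters of $B_0W$ have exponents $k_1,\dots,k_m$ and arcs $u_1,\dots,u_m$. Thus $k_1=2s+25$, and $|k_i|\le s$ for $i\ge2$. Primes denote the corresponding objects for $B_0W'$.

Fix $\rho_1$ and $\rho_2$ with $\ell=1$, and put $z=e^t$ and $w_i=ze^{k_i}$. By~\eqref{product}, the length $\lambda$ of $B_0W$ satisfies $2\cosh(\lambda/2)=z^{-m/2}e^{-\sum k_i/2}\,\Phi(z)$, where
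\begin{equation}\label{poly}
\Phi(z)=\tr\prod_{i=1}^m\begin{pmatrix}w_i&0\\0&1\end{pmatrix}A(u_i).
\end{equation}
This is a polynomial in $z$ with $\Phi(0)>0$. The two lengths agree for all $z>0$. Letting $z\to0$ we get $m=m'$. Hence $\Phi$ and $\Phi'$ are proportional, and they have the same zeros.

{\bf First we find a zero that belongs to the first intersection point.} Let $z$ be real with $-1800\le w_1\le0$. Then $|w_i|\le3\cdot10^{-8}e^{-s}$ for $i\ge2$. Write $\Phi=w_1N_{11}+N_{22}$, where
$$N=A(u_1)\prod_{i=2}^m\begin{pmatrix}w_i&0\\0&1\end{pmatrix}A(u_i).$$
Put $x_{m+1}=0$ and $x_i=w_i\,\mu_{u_i}(x_{i+1})$ for $i=m,\dots,2$. By~\eqref{mobius} and induction, $|x_i|\le10^{-6}e^{-s}$. Applying the factors of $N$ to $(0,1)^\top$ one at a time, we obtain
$$N_{22}=\prod_{i=1}^m\bigl(A(u_i)_{21}x_{i+1}+A(u_i)_{22}\bigr)>0,\qquad f:=\frac{N_{12}}{N_{22}}=\mu_{u_1}(x_2).$$

The transpose $N^\top$ is a product of the same kind, read in the opposite direction. Its arcs are $u_m^{-1},\dots,u_1^{-1}$, and $u_i^{-1}$ is preceded by the diagonal matrix containing $w_{i+1}$ when $i<m$. So $g:=N_{21}/N_{22}$ has the same description as $f$. Both $f$ and $g$ lie in $[1/30,30]$.

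Put $\tau_i=\tau(u_i)$ and $\varepsilon=\det N/N_{22}^2$. Then
\begin{equation}\label{error}
\frac{N_{11}}{N_{22}}=fg+\varepsilon,\qquad|\varepsilon|\le\prod_{i=2}^m|w_i|\prod_{i=1}^m4\tau_i<\frac1{1800}.
\end{equation}
Thus $1/1800\le fg+\varepsilon\le901$. By the Intermediate Value Theorem, $\Phi/N_{22}=1+w_1(fg+\varepsilon)$ vanishes at some $z$ with $1/901\le-w_1\le1800$. {\bf We fix this $z$.}

All the estimates above also apply to $B_0W'$, and $w_1'=w_1$. Since $\Phi'(z)=0$ as well, we get
\begin{equation}\label{equal}
fg+\varepsilon=f'g'+\varepsilon'.
\end{equation}

{\bf Next we compare the two words from both ends.} We write $\lesssim$ for an inequality up to a positive constant that may depend on $s$ and on the two words, but not on $\rho_1$ and $\rho_2$. The numbers $|z|$ and $|w_i|$ are bounded above and below by such constants.

Let $p$ be the least index with $(k_p,u_p)\ne(k'_p,u'_p)$. Let $q$ be the greatest index with $(u_q,k_{q+1})\ne(u'_q,k'_{q+1})$, where $k_{m+1}=k'_{m+1}=0$. Then $p\ge3$ and $q\ge2$. These indices do not depend on the metric.

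We have $x_p-x'_p=z\bigl(e^{k_p}\mu_{u_p}(x_{p+1})-e^{k'_p}\mu_{u'_p}(x'_{p+1})\bigr)$. So Lemma~\ref{nocancel} gives $\tau_p\lesssim|x_p-x'_p|\lesssim1$. Applying~\eqref{contract} to the $p-1$ common letters, we get
\begin{equation}\label{right}
\tau_1\cdots\tau_p\lesssim|f-f'|\lesssim\tau_1\cdots\tau_{p-1}.
\end{equation}
The same argument for $N^\top$, with Lemma~\ref{nocancel} applied to the letter with arc $u_q^{-1}$ and exponent $k_{q+1}$ and to its primed counterpart, gives
\begin{equation}\label{left}
\tau_q\cdots\tau_m\lesssim|g-g'|\lesssim\tau_{q+1}\cdots\tau_m.
\end{equation}

The two words share the arcs with indices less than $p$ and those with indices greater than $q$, and $\tau\le10$ for every arc. So by~\eqref{error}, both $|\varepsilon|$ and $|\varepsilon'|$ are $\lesssim$ each of the two upper bounds in~\eqref{right} and~\eqref{left}. Equation~\eqref{equal} can be rewritten as $(f-f')g+f'(g-g')=\varepsilon'-\varepsilon$. Hence
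\begin{equation}\label{sizes}
\tau_1\cdots\tau_p\lesssim\tau_{q+1}\cdots\tau_m,\qquad\tau_q\cdots\tau_m\lesssim\tau_1\cdots\tau_{p-1}.
\end{equation}

{\bf Finally we vary the metric.} Keep $\rho_2$ fixed, twist $F_1$ by $\theta$ along $c_\nu$, and renormalize $\rho_1$. The boundary length stays equal to $1$. By Lemma~\ref{twist} we have $-\log\tau_i=\theta I_\nu(u_i)+O(1)$ as $\theta\to+\infty$. Put $S_i=I(u_1)+\dots+I(u_i)$. Using~\eqref{sizes} for each $\nu$, we get the coordinatewise inequalities
$$S_{p-1}+S_{q-1}\le S_m\le S_p+S_q.$$

Write $W=B_1\cdots B_n$ and put $\Sigma_a=I(u_*)+I(B_1\cdots B_a)=S_{2a+2}$. For each $2\le i\le m$ there is $a\in\{1,\dots,n\}$ with $\Sigma_{a-1}\le S_{i-1}\le S_i\le\Sigma_a$. Indeed, for $i\ge3$ take the block containing the $i$-th letter. For $i=2$ take $a=1$ and use $I(v_*)=0$.

Applying this to $p$ and $q$, and using the symmetry of the inequalities, we find $1\le a\le b\le n$ with
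$$\Sigma_{a-1}+\Sigma_{b-1}\le\Sigma_n\le\Sigma_a+\Sigma_b.$$
For $P=B_1\cdots B_{a-1}$ and $Q=B_{b+1}\cdots B_n$ this says that
$$-I(B_a)\le I(u_*)+I(P)-I(Q)\le I(B_b).$$
So $W$ is $I(u_*)$-balanced, and Proposition~\ref{rigid} is proved. \qed

\subsection{Counting words}\label{subcount}
From now on {\bf all matrices and distances refer to the given point $X\in\T$,} and $\ell$ is the length of $d$ on $X$. The constants $C$, $\kappa>0$ and those in $O(1)$ depend only on $X$, unless stated otherwise. They may change from line to line.

Let $\|M\|$ be the sum of the absolute values of the entries of a matrix or vector $M$. Put $|W|=2\log\|M(W)\|$, and let $o=\sqrt{-1}$. Then $|W|=\dist(o,\rho(W)o)+O(1)$. For nonempty $W$, the length of the closed geodesic in the class of $W$ is at most $|W|$.

By Lemma~\ref{entries} and~\eqref{product}, for nonempty $W$ the two entries in each row of $M(W)$ have bounded ratio. Consequently
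\begin{equation}\label{additive}
|W_1|+|W_2|-C\le|W_1W_2|\le|W_1|+|W_2|.
\end{equation}
Lemma~\ref{entries} also gives, for a block $B=d_1^ku\,d_2^{k'}v$,
\begin{equation}\label{blocklength}
|B|=|k|\ell+\delta(u)+|k'|\ell+\delta(v)+O(1).
\end{equation}

\begin{lem}\label{count}
Let $n(R)$ be the number of words with $|W|\le R$.
\begin{enumerate}
\item We have $n(R)\le Ce^R$ for all $R$, and there is $\kappa_0>0$ such that $n(R)\ge\kappa_0e^R$ for large $R$.
\item For every $j$ we have $\sum_{W\in\B^j}e^{-|W|}\le\pi/2$.
\item The sum $\sum_{B\in\B}(1+\|I(B)\|)^6e^{-|B|}$ is finite.
\item Every arc is $s$-tame for large $s$. For large $s$ and all $R\ge1$, at most $CRe^{R-s\ell}$ words with $|W|\le R$ fail to be $s$-tame.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $X$ is compact, comparing areas shows that the number of $\gamma\in\pi_1(F)$ with $\dist(o,\gamma o)\le R$ is comparable to $e^R$. This gives the upper bound.

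If $\gamma\notin\langle d\rangle$, then one of $\gamma$, $a_1^*\gamma$, $\gamma a_2^*$, $a_1^*\gamma a_2^*$ has the form $Wd^k$ with $W$ nonempty. Such an element moves $o$ by $|W|+|k|\ell+O(1)$. Hence $\sum_{k\in\Z}n(R+C-|k|\ell)\ge\kappa e^R$ for large $R$. By the upper bound, the terms with $|k|$ above a suitable constant contribute at most half of this. Since $n$ is nondecreasing, the lower bound follows.

(2) The matrix of each letter maps $(0,\infty)$ into itself, and different letters of the same $G_i$ have disjoint images. So the open cones spanned by the columns of the matrices $M(W)$, $W\in\B^j$, are disjoint subsets of the positive quadrant. Since $\det M(W)=1$, the angle of such a cone is at least $\|M(W)\|^{-2}=e^{-|W|}$.

(3) By (2) and~\eqref{blocklength}, the sum of $e^{-\delta(u)}$ over all arcs is finite. Distinct lifts of $c_\nu$ are a definite distance apart, so $\|I(u)\|\le C\delta(u)+C$. A finitely generated Fuchsian group of the second kind has exponent of convergence less than $1$, see~\cite{Beardon}. Applied to $G_1$, this gives $\sum_{u\in U_1}e^{-\beta\delta(u)}<\infty$ for some $\beta<1$. Now use~\eqref{blocklength}.

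(4) Suppose that $u\in\langle d\rangle u'd_i^{\,j}u''\langle d\rangle$. Up to sign and diagonal factors on both sides, $A(u)$ equals $A(u')J^{-1}E(j\ell)A(u'')$. If $|j|$ exceeds a constant, then by Lemma~\ref{entries} every entry of this product is comparable in absolute value to $e^{(\delta(u')+|j|\ell+\delta(u''))/2}$. Multiplying the diagonal entries, we get
$$\delta(u)\ge\delta(u')+|j|\ell+\delta(u'')-C.$$
So every arc is $s$-tame for large $s$, and the sum of $e^{-\delta(u)}$ over the arcs that are not $s$-tame is at most $Ce^{-s\ell}$. By~\eqref{blocklength}, the sum of $e^{-|B|}$ over the blocks that are not $s$-tame is also at most $Ce^{-s\ell}$.

For a fixed block $B$, part (1) and~\eqref{additive} show that at most $CRe^{R-|B|}$ pairs $(W_1,W_2)$ satisfy $|W_1BW_2|\le R$. Summing over the blocks that are not $s$-tame finishes the proof.
\end{proof}

\subsection{Balanced words are rare}\label{subspread}
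The vector $I$ behaves along a word like a random walk in $\Z^6$, and such a walk is transient. The next two lemmas make this precise.

\begin{lem}\label{spread}
For all $j\ge0$ and $y\in\Z^6$ we have
$$\sum_{P\in\B^j,\ I(P)=y}e^{-|P|}\le C\,q_j,\qquad\text{where }q_j=\Bigl(\frac{\log(j+2)}{j+1}\Bigr)^3.$$
\end{lem}

\begin{proof}
By Lemma~\ref{count}(2) we may assume that $j$ is large. The product of the diagonal entries is supermultiplicative on matrices with nonnegative entries. So by Lemma~\ref{entries} there is a positive integer $n\le C\log j$ such that the matrix $M$ of every word with at least $n$ blocks satisfies $M_{12}M_{21}=M_{11}M_{22}-1\ge j$. Such an $M$ lies entrywise between $\xi\eta^\top$ and $(1+1/j)\xi\eta^\top$, where $\xi=(M_{12}/M_{22},1)^\top$ and $\eta^\top$ is the second row of $M$.

Put $r=\lfloor j/(n+1)\rfloor$ and write $P=Z_1N_1Z_2N_2\cdots Z_rN_r$. Here the $Z_i$ are single blocks, $N_1,\dots,N_{r-1}$ have $n$ blocks each, and $N_r$ consists of the remaining ones. Fix the words $N_i$, let $\xi_i,\eta_i$ be their vectors, and put $\eta_0=(1,1)^\top$. Since $(1+1/j)^r\le e$, the norm $\|M(P)\|$ lies between
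$$\|\eta_r\|\prod_{i=1}^r\eta_{i-1}^\top M(Z_i)\,\xi_i$$
and $e$ times this number. The entries of $\eta_{i-1}$ have bounded ratio, and so do the entries in each row of $M(Z_i)$. Hence the $i$-th factor is comparable to $\|\eta_{i-1}\|\,\|\xi_i\|\,e^{|Z_i|/2}$.

Normalize the weights $e^{-|P|}$ to a probability measure on the tuples $(Z_1,\dots,Z_r)$. By the above, this measure is at most $e^2$ times a product $\nu_1\times\dots\times\nu_r$ of probability measures on $\B$. Moreover $\nu_i(B)\ge\kappa e^{-|B|}$ for every block $B$, by Lemma~\ref{count}(2).

Choose affinely independent vectors $y_0,\dots,y_6$ among the $I(\omega_b)$. Under $\nu_i$, the vector $I(Z_i)$ takes each of these values with probability at least $\kappa$. So its characteristic function $\phi_i$ on $\R^6/\Z^6$ satisfies
$$|\phi_i(x)|^2\le1-\kappa\sum_{b=1}^6\sin^2\bigl(\pi\langle x,y_b-y_0\rangle\bigr).$$
The map $x\mapsto(\langle x,y_b-y_0\rangle)_b$ is a surjective endomorphism of the torus, so it preserves Haar measure. By Fourier inversion, the probability under the product measure that $\sum_iI(Z_i)$ takes any given value is at most
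$$\int\prod_{i=1}^r|\phi_i|\le\Bigl(\int_0^1e^{-\kappa r\sin^2(\pi x)/2}\,dx\Bigr)^6\le Cr^{-3}\le Cq_j.$$
Now sum over the choices of the $N_i$, using Lemma~\ref{count}(2).
\end{proof}

\begin{lem}\label{rare}
The number of $y$-balanced words with $|W|\le R$ is at most $\Theta(y)e^R$, where $\Theta(y)$ does not depend on $R$ and tends to $0$ as $\|y\|\to\infty$.
\end{lem}

\begin{proof}
A $y$-balanced word has the form $PBV'Q$ or $PV'BQ$, where $(P,Q,B)$ satisfies~\eqref{balanced}. For a fixed triple there are at most $Ce^{R-|P|-|Q|-|B|}$ choices of $V'$, by~\eqref{additive} and Lemma~\ref{count}(1). So we may take
$$\Theta(y)=C\sum_{j,j'\ge0}\ \sum_{B\in\B}\Theta_{j,j',B}(y),\qquad\Theta_{j,j',B}(y)=\sum e^{-|P|-|Q|-|B|},$$
where the last sum is over the pairs $(P,Q)\in\B^j\times\B^{j'}$ satisfying~\eqref{balanced}. The total weight of $\B^j\times\B^{j'}$ is finite, so each $\Theta_{j,j',B}(y)$ tends to $0$ as $\|y\|\to\infty$.

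Fix whichever of $P,Q$ has fewer blocks, and apply Lemma~\ref{spread} to the other one. This gives the bound
$$\Theta_{j,j',B}(y)\le C\,q_{\max(j,j')}\,(2\|I(B)\|+1)^6e^{-|B|},$$
which does not depend on $y$. It is summable, by Lemma~\ref{count}(3) and because $\sum_j(2j+1)q_j<\infty$. The lemma follows by dominated convergence.
\end{proof}

\subsection{The end of the proof}
Fix any $v_*\in U_2$. By Lemma~\ref{rare} we can fix $u_*=\omega_b$, with $b$ large, so that $\Theta(I(u_*))\le\kappa_0/4$. From here on the constants may also depend on $u_*$ and $v_*$.

Let $L$ be large. By Lemma~\ref{count}(4) we can choose an integer $s$ with $s\ell=\log L+O(1)$ so that $v_*$ is $s$-tame and, for every $1\le R\le L$, at most $\kappa_0e^R/4$ words with $|W|\le R$ fail to be $s$-tame. By~\eqref{blocklength}, the block $B_0=d^{\,2s+25}u_*v_*$ has $|B_0|=2\log L+O(1)$. Put $R=L-|B_0|$.

At least $\kappa_0e^R/2-1$ nonempty words with $|W|\le R$ are $s$-tame and not $I(u_*)$-balanced. For large $L$ this number is at least $\kappa e^L/L^2$. By~\eqref{additive}, each of the corresponding classes $B_0W$ has length at most $L$ on $X$. By Proposition~\ref{rigid}, no two of them are length equivalent. This proves Theorem~\ref{main}. \qed

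\section{Proof of Theorem~\ref{generic}}

If $\alpha$ and $\beta$ are not length equivalent, then $\{\ell_\alpha=\ell_\beta\}$ is a proper real analytic subset of the connected manifold $\T$. There are countably many such pairs. Let $X$ lie outside the union of these subsets. Then classes that are not length equivalent have different lengths on $X$, and Theorem~\ref{main} gives the lower bound for $N_X(L)$.

The upper bound and the estimate of the mean multiplicity follow from Huber's theorem. An element of translation length $\lambda$ has trace $\pm2\cosh(\lambda/2)$, so the statement about traces is obtained by taking $L=2\log x+o(1)$. \qed

\section{Comparing Two Classes Explicitly}

We conclude with an example which shows why balanced words have to be removed. Fix $v_*\in U_2$, let $B=\omega_0v_*$, and consider the two words
$$W=(dB)(d^2B),\qquad W'=(d^2B)(dB).$$
Take $s\ge2$ so large that $\omega_0$ and $v_*$ are $s$-tame, and put $K=2s+25$.

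{\it First let $u_*=\omega_0$.} Then $B_0=d^KB$. A word in two elements of $SL_2$ has the same trace as the word read backwards~\cite{Horowitz}. Reading $d^KB\,dB\,d^2B$ backwards as a word in $d$ and $B$, we get a conjugate of $d^KB\,d^2B\,dB$. So $B_0W$ and $B_0W'$ are length equivalent. This agrees with Proposition~\ref{rigid}: the left side of~\eqref{balanced} vanishes for $y=I(\omega_0)$, $P$ empty, $V=dB$ and $Q=d^2B$.

{\it Now let $u_*=\omega_9$.} We have $I(\omega_9)=(8,7,6,5,4,3)$, while both blocks of $W$ have $I=(1,2,3,4,5,6)$. In any decomposition $W=PVQ$ with $V$ nonempty, $Q$ has at most one block. So the first coordinate of $I(\omega_9)+I(P)-I(Q)$ is at least $7$, whereas the right side of~\eqref{balanced} equals $6$. Thus $W$ is not $I(\omega_9)$-balanced. By Proposition~\ref{rigid}, the classes $d^K\omega_9v_*W$ and $d^K\omega_9v_*W'$ have different lengths on a generic hyperbolic surface.

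\end{document}
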